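\documentclass{amsart}
\usepackage{amsmath,amssymb,bm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}[1]{\mathbb{CP}^{#1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\Cl}{C\!\ell}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bG}{\bm{G}}

\begin{document}
\title{On the Fukaya category of a Fano complete intersection in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

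\begin{abstract}
We prove Kontsevich's homological mirror symmetry conjecture for every Fano complete intersection of hypersurfaces of a common degree in projective space. The mirror is a crepant resolution of the Hori--Vafa model. In codimension one this is a theorem of Sheridan. In higher codimension the superpotential has non-isolated singularities, and we compute the Fukaya category from Pochhammer cycles attached to the bounded chambers of a hyperplane arrangement. For Fano complete intersections of arbitrary multidegree, we prove the conjecture over all but one of the eigenvalues of quantum multiplication by $c_1$, by computing the disc potential of a monotone Lagrangian torus. No weak bounding cochains are needed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper extends Sheridan's proof of homological mirror symmetry for Fano hypersurfaces \cite{She16} to higher codimension. That proof rests on one immersed Lagrangian sphere, which is mirror to an isolated critical point of the superpotential. For a complete intersection, the critical point is replaced by a union of projective toric varieties, and both the generators and their $A_\infty$ structure have to be found in a different way. We recall the relevant quantum cohomology in \S\ref{subsec:qh}, and state our results in \S\ref{subsec:hms}.

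\subsection{Quantum cohomology}\label{subsec:qh}

Let $X\subset\CP{n-1}$ be a smooth complete intersection of degrees $a_1,\ldots,a_k\ge2$, with the Fubini--Study form. We assume that its dimension $m$ and its Fano index $\rho$ satisfy
\[ m:=n-k-1\ge 2,\qquad \rho:=n-\textstyle\sum a_i\ge1. \]
We write $\cF(X)_w$ for the $\C$-linear, $\Z/2$-graded monotone Fukaya category of \cite[\S2.3]{She16}. Its objects are oriented, spin, monotone Lagrangians $L$ with rank-one local systems, whose count $w(L)$ of Maslov index $2$ discs equals $w$. It is trivial unless $w$ is an eigenvalue of $c_1\star$. Let $P$ be the hyperplane class, and put
\[ A:=\prod a_i^{a_i},\qquad \bw:=\begin{cases}0&\text{if }\rho\ge2,\\ -\prod a_i!&\text{if }\rho=1.\end{cases} \]

\begin{proposition}[\cite{Giv96,Ke18}]\label{prop:qh}
In $QH^*(X)$ we have
\begin{equation}\label{eq:giv} (P-\bw)^{m+1}=A\,(P-\bw)^{m+1-\rho}. \end{equation}
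The eigenvalues of $c_1\star$ are the \emph{big} eigenvalue $\bw$ and the \emph{small} eigenvalues $\bw+\rho\xi$, where $\xi^\rho=A$. The generalized eigenspace $QH^*(X)_w$ of each small eigenvalue has rank $1$.
\end{proposition}

The relation is \cite[Corollaries 9.3 and 10.9]{Giv96}. Ke proves that the positive small eigenvalue is simple on even cohomology. The same then holds on all of the cohomology by \cite[Appendix A]{GI19}, and for the other small eigenvalues by the $\Z/2\rho$-grading.

\subsection{Homological mirror symmetry}\label{subsec:hms}

The Hori--Vafa mirror \cite{HV00} has a natural partial compactification,
\[ \{t_1\cdots t_n=y_1^{a_1}\cdots y_k^{a_k}\}\subset\C^{n+k},\qquad W:=\sum t_j-\sum y_i+\bw. \]
This is the affine toric variety of the cone spanned by the $kn$ vectors $(a_ie_j,f_i)$ in the lattice $\{(\alpha,\beta)\in\Z^n\oplus\Z^k:\sum\alpha_j=\sum a_i\beta_i\}$. Here $e_j$ and $f_i$ are the standard bases.

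A \emph{staircase} is a maximal chain in $\{1,\ldots,k\}\times\{1,\ldots,n\}$ for the product order. It is given by integers $1=j_0\le j_1\le\cdots\le j_k=n$, its $i$th row being the interval $[j_{i-1},j_i]$. The staircases form the standard regular triangulation of a product of two simplices, so they subdivide our cone.

\begin{definition}
The mirror to $X$ is $(\cY,W)$, where $\cY$ is the smooth toric Deligne--Mumford stack whose maximal cones are the staircases.
\end{definition}

We write $Y$ for the smooth toric variety obtained by setting all $a_i=1$. It resolves $\{x_1\cdots x_n=y_1\cdots y_k\}$. If all $a_i$ equal $a$, then
\[ \cY=[Y/\Gamma^*],\qquad W=\sum x_j^a-\sum y_i+\bw, \]
where $\Gamma:=(\Z/a)^n/(\Z/a)$, and its character group $\Gamma^*$ multiplies the $x_j$ by $a$th roots of unity with product $1$. For $k=1$ this is the mirror used in \cite{She16}.

\begin{lemma}\label{lem:crit}
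Each small eigenvalue is the value of $W$ at exactly one critical point, which is non-degenerate and lies in the open torus. All other critical points lie over the origin of $\C^{n+k}$, where $W=\bw$.
\end{lemma}
\begin{proof}
Differentiating along the torus action shows that $t_j=\xi$ and $y_i=a_i\xi$ at a critical point, for some $\xi$. Hence $\xi=0$ or $\xi^\rho=A$, and $W=\bw+\rho\xi$. For $\xi\ne0$, the Hessian in logarithmic coordinates is the form $\xi(\sum\alpha_j^2-\sum a_i\beta_i^2)$ on the hyperplane $\sum\alpha_j=\sum a_i\beta_i$. It is non-degenerate because $n\ne\sum a_i$.
\end{proof}

Homological mirror symmetry predicts that $D^\pi\cF(X)_w\cong D^\pi MF(\cY,W-w)$ for all $w\in\C$, where $MF$ denotes matrix factorizations and $D^\pi$ the split-closed triangulated envelope. Our main result concerns the big eigenvalue.

\begin{theorem}\label{thm:big}
If $a_1=\cdots=a_k$, then there is a quasi-equivalence of $\C$-linear, $\Z/2$-graded $A_\infty$ categories
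\[ D^\pi\cF(X)_{\bw}\cong D^\pi MF(\cY,W-\bw). \]
\end{theorem}

\begin{remark}
The case $k=1$ is due to Sheridan \cite{She16}, so we give the proof for $k\ge2$. For two quadrics in $\CP{2g+1}$, Smith \cite{Smi12} identified the big component with the Fukaya category of a curve of genus $g$, whose mirror is known by \cite{Sei11,Efi12}. We know of no earlier computation of the big component for any other complete intersection of codimension at least $2$ and dimension at least $3$. The new cases include intersections of three quadrics, or of two cubics, in $\CP{6}$.
\end{remark}

The strategy is that of Seidel \cite{Sei02} and Sheridan: compute in the complement of a divisor, then deform. We present $X$ as a $\Gamma$-cover of $\CP{m}$ branched along $n$ real hyperplanes. The wrapped Floer cohomology of their bounded chambers is known by work of Lekili--Polishchuk \cite{LP20} and Lee--Li--Liu--Mak \cite{LLLM24}. We find factorizations on $Y$ with the same morphism algebra, and closed Lagrangians which represent Koszul complexes on the chambers. The Hochschild cohomology of the mirror then leaves $n$ deformation parameters. A Picard--Lefschetz argument shows that none of them vanishes, and \eqref{eq:giv} determines their product.

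\begin{remark}
Mirror symmetry for complete intersections in algebraic tori was studied in \cite{MSZ23}, and for complements of line arrangements in \cite{LP21}. We use neither result, since we need gradings and explicit closed Lagrangians. The passage from a wrapped category to a compactification, by way of closed Lagrangians, is also the plan of \cite{GHHPS24} for Calabi--Yau hypersurfaces.
\end{remark}

For the small eigenvalues we need no assumption on the degrees.

\begin{theorem}\label{thm:small}
There is a monotone Lagrangian torus in $X$ which, with a suitable local system, split-generates $\cF(X)_w$ for each small eigenvalue $w$. Moreover
\[ D^\pi\cF(X)_w\cong D^\pi(\Cl_m)\cong D^\pi MF(\cY,W-w), \]
where $\Cl_m$ is the Clifford algebra of a non-degenerate form of rank $m$.
\end{theorem}

\begin{remark}
For hypersurfaces, Sheridan proved the equivalence after enlarging the category by weak bounding cochains, and El Alami \cite{ElA21,ElA23} found generating tori. Tori in hypersurfaces with Hori--Vafa potential are also constructed in \cite{DTVW26}. We count discs directly, using a toric degeneration in the spirit of \cite{NNU10}.
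\end{remark}

\begin{remark}
Together, the two theorems prove homological mirror symmetry for all $w$ when the degrees are equal. We do not prove it over the big eigenvalue when the degrees differ. In that case we have no presentation of $X$ as a cover branched along hyperplanes, and we lack a substitute for Theorem \ref{thm:chambers}.
\end{remark}

\subsection{Organization of the paper}

In \S\ref{sec:gen} we record two generation criteria, and in \S\ref{sec:def} the algebra common to the two sides. The Fukaya category computations, including the proof of Theorem \ref{thm:small}, are in \S\ref{sec:fuk}. The matrix factorization computations and the proof of Theorem \ref{thm:big} are in \S\ref{sec:mf}.

\section{Generation criteria}\label{sec:gen}

\subsection{The monotone Fukaya category}

Let $\mathcal G\subset\cF(X)_w$ be a full subcategory. We use the following facts from \cite[\S2]{She16}. The map $\OC:HH_*(\mathcal G)\to QH^*(X)_w$ is $QH^*(X)$-linear. If its image contains the unit $e_w$, then $\mathcal G$ split-generates. If $QH^*(X)_w$ has rank $1$, then any non-zero object split-generates.

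We also use a theorem of Ganatra \cite{Gan16} and Sanda \cite{San21}. If $\mathcal G$ is homologically smooth, then $\OC$ is injective, and the Poincar\'e pairing is non-degenerate on its image.

\begin{lemma}\label{lem:auto}
Suppose that a finite group $\Gamma$ acts symplectically on $X$, and that $QH^*(X)^\Gamma$ is generated by $P$. Then every non-zero, $\Gamma$-invariant, homologically smooth $\mathcal G\subset\cF(X)_w$ split-generates.
\end{lemma}
\begin{proof}
The image $I$ of $\OC$ is an ideal. It is non-zero, because $HH_*(\mathcal G)$ is dual to the unital algebra $HH^*(\mathcal G)$. We have a splitting $QH^*(X)=I\oplus I^\perp$ into ideals, so $I$ is generated by an idempotent. This idempotent is $\Gamma$-invariant, so it lies in $QH^*(X)^\Gamma_w$. That ring is local, since it is generated by $P$ and $c_1=\rho P$. Hence the idempotent is $e_w$.
\end{proof}

\subsection{The wrapped Fukaya category}

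We use wrapped Fukaya categories over $\Z$ as in \cite{GPS20,GPS24}, graded by the first homology of the Lagrangian Grassmannian. A Lagrangian is \emph{anchored} if it is equipped with a lift to the universal abelian cover of that Grassmannian. The generation theorem of \cite{CDGG24,GPS24} has the following precise form (compare \cite{Laz19}).

\begin{lemma}\label{lem:cocore}
Let $U$ be a Weinstein manifold with skeleton $\fc$, and let $V$ be a closed exact anchored Lagrangian brane. Suppose that $V$ meets $\fc$ transversely, and only in cores of critical handles with properly embedded cocores. Then $V$ is isomorphic to a twisted complex with one term for each point of $V\cap\fc$. That term is a shift of the corresponding cocore. In the universal abelian cover of $U$, it is dual to the core which the lift of $V$ meets at the given point.
\end{lemma}
\begin{proof}
By \cite{GPS24}, taking the product with $i\R$ embeds the wrapped category of $U$ fully faithfully in that of $U\times\C$, stopped at $\fc\times\{\pm\infty\}$. It sends cocores to linking discs. The boundary of the image of $V$ consists of two Legendrian lifts of $V$. Rotating one of them past $+\infty$ produces a zero object, and crosses the stop once for each point of $V\cap\fc$. The wrapping exact triangle of \cite{GPS24} contributes one linking disc at each crossing, anchored as stated.
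\end{proof}

\section{Deformation theory}\label{sec:def}

From now on, except in \S\ref{subsec:small}, we assume that $k\ge2$ and that all $a_i$ equal $a$. For $S\subset\{1,\ldots,n\}$ we write $x_S:=\prod_{j\in S}x_j$, and similarly for other variables.

\subsection{Gradings}

Let $\bG$ be the abelian group generated by $1,\chi_1,\ldots,\chi_n$, with the single relation $\sum\chi_j=2k$. The $\chi_j$ are even. We put
\[ \deg x_j=\chi_j,\qquad \deg y_i=2,\qquad \deg r_j=2-a\chi_j. \]
Let $R:=\C[r_1,\ldots,r_n]$, $\fm:=(r_1,\ldots,r_n)$ and $T:=r_1\cdots r_n$, so that $\deg T=2\rho$.

The group $\bG$ is free on $1,\chi_2,\ldots,\chi_n$. We call the coefficient of $1$ the \emph{cohomological degree}, and the remaining part the \emph{weight}. The \emph{height} is the homomorphism $\bG\to\Q$ with $1\mapsto1$ and $\chi_j\mapsto2k/n$. Because $\rho>0$, all of $x_j$, $y_i$ and $r_j$ have positive height.

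\subsection{The chamber algebra}\label{subsec:B}

We consider sequences $s=(1=s_1\le\cdots\le s_k\le n)$, and call $s$ \emph{strict} if $s_1<\cdots<s_k<n$. A strict sequence divides $\{1,\ldots,n\}$ into non-empty \emph{blocks}
\[ J_i(s):=(s_i,s_{i+1}],\qquad 0\le i\le k, \]
where $s_0:=0$ and $s_{k+1}:=n$. Thus $J_0(s)=\{1\}$. Let $b_s(j)$ be the index of the block containing $j$, and let $F(s)$ be the union of the blocks of size at least $2$.

Let $B$ be the $\bG$-graded category whose objects are the strict sequences, with
\begin{equation}\label{eq:B}
B(s,t):=\Z[x_1,\ldots,x_n]\big/\big(x_{J_i(s)\cap J_i(t)}:0\le i\le k\big)\cdot\epsilon_{st}.
\end{equation}
Put $m_{st}:=\prod_jx_j^{\max(b_s(j)-b_t(j),0)}$. The element $\epsilon_{st}$ has the degree of $m_{st}$. Composition is linear in the $x_j$, and
\begin{equation}\label{eq:prod} \epsilon_{tu}\epsilon_{st}=\frac{m_{st}m_{tu}}{m_{su}}\,\epsilon_{su}. \end{equation}
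If $B(s,t)\ne0$, then $|b_s-b_t|\le1$. So when all three spaces in \eqref{eq:prod} are non-zero, the coefficient is the product of those $x_j$ for which $b_s(j)=b_u(j)\ne b_t(j)$.

The category $B$ is concentrated in cohomological degree $0$, so any $A_\infty$ category with cohomology $B$ is formal. Let $C_s$ be the Koszul complex of the endomorphisms $x_j$, $j\in F(s)$, of the object $s$. The other $x_j$ act on $s$ by zero.

\begin{lemma}\label{lem:finite}
Any perfect complex $V$ over $B\otimes\C$ with finite-dimensional endomorphism algebra is split-generated by the $C_s$.
\end{lemma}
\begin{proof}
The $x_j$ are central and have positive height, so they act nilpotently on $V$. For large $l$, the complex $V$ is therefore a summand of its tensor product with the Koszul complex of $x_1^l,\ldots,x_n^l$. This is built by cones from the Koszul complexes of $x_1,\ldots,x_n$ on the objects $s$, and those are sums of shifts of the $C_s$.
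\end{proof}

\subsection{A classification result}

Let $\mathscr H$ be a minimal, strictly unital, $\bG$-graded $A_\infty$ category over $\C$, with finitely many objects and finite-dimensional morphism spaces. A \emph{deformation} is a graded, strictly unital, possibly curved $A_\infty$ structure on $\mathscr H\otimes R$ which reduces to the given one modulo $\fm$. The coefficient of $r_j$ defines its $j$th \emph{first-order class} in $HH^*(\mathscr H)$. Consider two conditions.
\begin{enumerate}
\item[(D1)] For each object $V$, the space $\hom(V,V)\otimes\fm$ vanishes in degree $1$.
\item[(D2)] If $r^{\bm c}$ is a monomial of order at least $2$, then $HH^*(\mathscr H)\cdot r^{\bm c}$ vanishes in degree $2$, unless $\rho=1$ and $r^{\bm c}=T$. In that case it is spanned by $T$ times the unit.
\end{enumerate}
The following is a variant of \cite[\S6.2]{She16}.

\begin{proposition}\label{prop:vers}
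Assume \textup{(D1)} and \textup{(D2)}. Let $\mu$ and $\eta$ be deformations with the same first-order classes. After adding $wT$ times the unit to the curvature of $\eta$, for some $w\in\C$ which is zero unless $\rho=1$, they are related by a strictly unital formal diffeomorphism. The same holds over $R/(r_i:i\ne j)$.
\end{proposition}
\begin{proof}
Use normalized Hochschild cochains. If $\mu\equiv\eta$ modulo $\fm^l$, then the terms of order $l$ in $\mu-\eta$ form a cocycle of degree $2$. Its class vanishes, by hypothesis if $l=1$ and by (D2) otherwise, apart from a multiple of $T$ which we absorb into the curvature of $\eta$. A primitive has no component of length zero, by (D1). It therefore defines a formal diffeomorphism making $\mu\equiv\eta$ modulo $\fm^{l+1}$. The composition of these diffeomorphisms converges. Each of its multilinear terms is polynomial in $r$, because the $r_j$ have positive height.
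\end{proof}

\section{Computations in the Fukaya category}\label{sec:fuk}

\subsection{Fermat complete intersections}\label{subsec:fermat}

All smooth complete intersections of given degrees are symplectomorphic. We may therefore take
\[ X=\Big\{\sum_{j=1}^n j^{\,i-1}z_j^a=0\ \text{ for }1\le i\le k\Big\}. \]
The maximal minors of the coefficient matrix are non-zero. So $X$ is smooth, and the divisors $D_j:=\{z_j=0\}$ form a normal-crossings divisor $D$.

The coordinates $\ell_j:=z_j^a$ identify $X/\Gamma$ with a linear subspace $\CP{m}\subset\CP{n-1}$, in which the hyperplanes $H_j:=\{\ell_j=0\}$ are in general position. In particular $QH^*(X)^\Gamma$ is generated by $P$. Put
\[ U:=X\setminus D,\qquad M:=U/\Gamma=\CP{m}\setminus\textstyle\bigcup H_j. \]
We normalize $\ell_1=1$, so that $M\subset\C^m$.

The grading group of $M$ is $\bG$. Here $2-\chi_j$ is the degree attached in \cite[\S3.1]{She16} to a small disc meeting $H_j$ once, and the relation comes from a line. Cohomological degree is the grading defined by a volume form with simple poles along $H_2,\ldots,H_n$, and weight is the grading by $H_1(M)$. The grading group of $U$ is the subgroup generated by $1$ and the $a\chi_j$.

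We use immersed Lagrangians in $M$ whose lifts to $U$ are embedded. Their Floer theory is defined in $U$ or $X$, with $\Gamma$-equivariant choices, and is $\bG$-graded \cite[\S7.3]{She16}. We need the following properties of the monotone relative Fukaya category of $(X,D)$, from \cite[\S3 and \S5.1]{She16}.
\begin{enumerate}
\item[(R1)] Closed exact anchored branes form a $\bG$-graded, $R$-linear, strictly unital $A_\infty$ category, in which $V$ has curvature $w(V)T$ times the unit. Here $w(V)=0$ unless $\rho=1$. Modulo $\fm$, this is the exact Fukaya category.
\item[(R2)] Take all lifts of objects with $w(V)=w$, remove the curvature, and set $r_j=1$. The result is a full subcategory of $\cF(X)_w$.
\item[(R3)] On those objects, the closed--open map is a homomorphism of $R$-algebras, and it sends $P$ to $[r_j\,\partial\mu^*/\partial r_j]+wT$, for any $j$.
\end{enumerate}
By homological perturbation, (R1) gives a deformation of a minimal model of any finite subcategory. Condition (D1) always holds for it. Indeed, $1-\deg r^{\bm c}$ lies in the grading group of $U$. In such degrees $HF^*(V,V)$ is the ordinary cohomology of an embedded lift, which has weight $0$ and non-negative degree. But a non-constant monomial $r^{\bm c}$ of weight $0$ is a power of $T$, and has degree at least $2$.

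We will move between several Liouville structures on $M$. Put $\sigma_j:=\log|\ell_j|$ for $j\ge2$. Let $\Psi$ be an exhausting function on $\R^{n-1}$ with positive definite Hessian. Then $\phi:=\Psi\circ\sigma$ is exhausting and strictly plurisubharmonic. The Fubini--Study potential on $U$ is of this form.

\begin{lemma}\label{lem:liouville}
There is a constant $C$, independent of $\Psi$, such that $\phi\le\max_{|\sigma|\le C}\Psi$ at every critical point of $\phi$.
\end{lemma}
\begin{proof}
Cover $\CP{m}$ by finitely many relatively compact charts, in each of which the hyperplanes that appear are coordinate hyperplanes $\{\zeta_l=0\}$. In such a chart, the radial vector field $v:=\sum_l|\zeta_l|\log|\zeta_l|\,\partial/\partial|\zeta_l|$ is bounded, and $|\sigma-v(\sigma)|\le C$. By convexity, $d\phi(v)\ge\Psi(\sigma)-\Psi(\sigma-v(\sigma))$.
\end{proof}

Linear interpolation between two choices of $\Psi$ is therefore a Stein homotopy. It identifies the Liouville completions \cite{CE12} and their wrapped categories. Each real chamber is conical throughout, being a component of the fixed locus of conjugation, so it defines the same object for all $\Psi$. A closed exact Lagrangian can be transported from one structure to another, and then shrunk into $M$ by the Liouville flow.

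\subsection{The bounded chambers}

A sign vector is realized by a non-zero real solution of $\sum_jj^{\,i-1}\ell_j=0$, $1\le i\le k$, if and only if it has at least $k$ sign changes, zeros being ignored. Indeed, fewer changes can be matched by a polynomial in $j$ of degree less than $k$. Conversely, any $k+1$ indices support an alternating solution, and we can add such solutions.

A chamber is bounded when its closure misses $H_1$. This means that it has exactly $k$ sign changes, one of them between $1$ and $2$. So the bounded chambers are indexed by the strict sequences: $L_s$ is the chamber on which $\ell_j$ has sign $(-1)^{b_s(j)}$. Let $\Pi_s$ be its closure. Counting sign changes again gives
\begin{equation}\label{eq:faces}
\Pi_s\cap\Pi_t\cap\bigcap_{j\in S}H_j\ne\emptyset\iff J_i(s)\cap J_i(t)\not\subset S\ \text{ for all }i.
\end{equation}
In particular $\Pi_s$ is combinatorially a product of simplices, with facets indexed by $F(s)$.

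\begin{theorem}[{\cite[Theorem 1.2]{LLLM24}; see also \cite{LP20}}]\label{thm:chambers}
Over $\Z$, the wrapped Floer cohomology category of the chambers $L_s$ is isomorphic to $B$.
\end{theorem}

We explain how this follows from the form of the result in \cite{LLLM24}. There the answer is the hypertoric convolution algebra. Its morphism spaces are quotients of a polynomial ring by the $x_S$ for which the intersection in \eqref{eq:faces} is empty. The product of two generators is a third generator, multiplied by the $x_j$ for which the middle chamber is separated from both others by $H_j$. This agrees with \eqref{eq:B} and \eqref{eq:prod}.

The computation is made with a stop at infinity. Near a normal-crossings divisor, the wrapping can be taken to rotate about the components. A bounded chamber then stays close to $\Pi_s$ for all time. So this wrapping is cofinal with or without the stop \cite{GPS20}.

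The isomorphism also respects the $\bG$-grading. The element $x^{\bm v}\epsilon_{st}$ is the chord which winds $v_j+\frac12|b_s(j)-b_t(j)|$ times about $H_j$. Our volume form has logarithmic poles and is real on the chambers, so this chord has cohomological degree $0$. Anchor $L_s$ by the branches $\pm\pi b_s(j)$ of $\arg\ell_j$, with the appropriate overall sign. Then the weight of the chord is that of $x^{\bm v}m_{st}$.

Next we realize the chambers as cocores. Take $\Psi=\sum h(\sigma_j)$, where
\[ h(\sigma)=e^\sigma-c\sigma\qquad\text{or}\qquad h(\sigma)=(\sigma-c)^2. \]
Choose $c$ so large that $h'(\sigma_j)<0$ on all bounded chambers. At a point of $L_s$, the Hessian of $\phi$ is $\sum(h''-h')(d\ell_j/\ell_j)^2$ in the real directions, and $\sum h'(d\ell_j/\ell_j)^2$ in the imaginary ones. Hence $L_s$ contains exactly one critical point $c_s$. It is non-degenerate of index $m$, and $L_s$ is its cocore. Perturb $\phi$ away from the $\Pi_s$ to make it Morse.

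The skeleton $\fc$ is compact, and it meets $L_s$ only at $c_s$. A point near $c_s$ but not on the core flows out along $L_s$, past all critical values. Therefore:
\begin{equation}\label{eq:nbhd}
\text{near $\Pi_s\subset\C^m$, the skeleton is a small disc in the core of $c_s$.}
\end{equation}

\subsection{The immersed Lagrangians}

The following Lagrangians are versions of the classical Pochhammer cycles. The push-off used to construct them is modelled on that of \cite{She11}.

\begin{proposition}\label{prop:V}
For each strict $s$, there is a closed exact anchored brane $V_s$ in $M$, with embedded lifts to $U$, which corresponds to $C_s$ under Theorem \ref{thm:chambers}.
\end{proposition}
\begin{proof}
Write $F=F(s)$, and use $h=e^\sigma-c\sigma$.

\emph{Construction.} Change signs so that all $\ell_j$ are positive on $L_s$. Adjoining square roots $q_j$ of $\ell_2,\ldots,\ell_n$ gives a smooth variety $M_2\subset\C^{n-1}$. Our symplectic form pulls back to a multiple of the flat one.

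Let $\Sigma$ be the part of $M_2\cap\R^{n-1}$ on which $q_j>0$ for all $j\notin F$. It is a closed Lagrangian, glued from $2^{|F|}$ copies of $\Pi_s$. It is stably parallelizable, and it is homeomorphic to the cubical complex
\begin{equation}\label{eq:cube} \prod_{|J_i(s)|\ge2}\partial\big([0,1]^{J_i(s)}\big). \end{equation}

Move $\Sigma$ for a short time by the Hamiltonian vector field $i\nabla g$, where $g:=\sum_{j\in F}\operatorname{Re}q_j$. Where $q_j=0$, the $j$th coordinate vector is tangent to $M_2$, so $dq_j(\nabla g)=1$. On the resulting Lagrangian $V_s$ we therefore have $q_j\ne0$ and $\arg q_j\in(-\pi/2,3\pi/2)$ for $j\in F$. For $j\notin F$ we have $\operatorname{Re}q_j>0$.

Thus $V_s$ immerses into $M$, and each $\arg\ell_j$ is single-valued on it. It is exact, because the Liouville form differs from the flat one by a multiple of $d\arg\prod\ell_j$. Its Maslov class vanishes, because $M_2$ has a holomorphic volume form which is real on $\Sigma$. So $V_s$ can be anchored. A path between the two branches at a double point winds $0$ or $\pm1$ times about each of $H_2,\ldots,H_n$, and not always $0$ times. As $a\ge2$, the lifts to $U$ are embedded.

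\emph{The twisted complex.} Fix a spin structure. By \eqref{eq:nbhd}, $V_s$ meets $\fc$ transversely in $2^{|F|}$ points, one on each sheet over $L_s$. On these sheets each $\arg\ell_j$, $j\in F$, is close to $0$ or to $2\pi$.

By Lemma \ref{lem:cocore}, $V_s$ is isomorphic to a complex of free $B(s,s)$-modules. After a shift, it has one generator $g_S$ of weight $\sum_{j\in S}\chi_j$ for each $S\subset F$. The differential preserves weight, so
\[ dg_S=\sum_{S'\subsetneq S}c_{S,S'}\,x_{S\setminus S'}\,g_{S'},\qquad c_{S,S'}\in\Z. \]

Over any field this complex has finite-dimensional cohomology, namely $HF^*(L_s,V_s)$. It therefore becomes acyclic when we set $x_j=1$ for one $j\in F$, and all other variables to $0$. Hence $c_{S,S\setminus j}$ is non-zero modulo every prime, and so equals $\pm1$. It follows that $g_S$ has cohomological degree $-|S|$, up to a common shift. This forces all the other coefficients to vanish.

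\emph{Signs.} The complex thus differs from $C_s$ by a sign on each edge of the cube $[0,1]^F$. The equation $d^2=0$ says that these signs form a cocycle on \eqref{eq:cube}, since $x_ix_j\ne0$ for distinct $i,j\in F$ unless $\{i,j\}$ is a block. Cohomologous cocycles give isomorphic complexes. We obtain a map from spin structures on $V_s$ to $H^1(\Sigma;\Z/2)$.

This map is injective. Indeed, the Floer cohomology between two different spin structures on a lift is the cohomology of a product of spheres with coefficients in a non-trivial rank-one local system, and this vanishes over $\C$. The two sets have the same size, so some spin structure gives $C_s$.
\end{proof}

\begin{proposition}\label{prop:allcompact}
Every closed exact anchored brane $V\subset U$ is split-generated by the $V_s$ in the exact Fukaya category.
\end{proposition}
\begin{proof}
Use $h=(\sigma-c)^2$. Outside a compact set, the K\"ahler metric extends to a Hermitian metric on the logarithmic tangent bundle of $\CP{m}$.

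Let $f:=-\sum\sigma_j$. Its differential is the real part of a logarithmic form with non-zero residues. So $|\nabla f|$ is bounded, and is bounded away from zero outside a compact set. Since $f$ is pluriharmonic, $\nabla f$ is the symplectic vector field dual to $\pm d\arg\prod\ell_j$. This form is exact on $V$, so the flow moves $V$ by a Hamiltonian isotopy $V^\tau$.

We determine the critical points of $f$. At such a point, evaluate $\sum d\ell_j/\ell_j=0$ on the imaginary part of the point. This gives $\sum(\operatorname{Im}\ell_j)^2/|\ell_j|^2=0$, so the point is real. On an unbounded chamber, $f$ is strictly monotone along a recession direction. On $L_s$ it is proper and strictly convex. So there is one critical point in each $L_s$ and no others, and $L_s$ is its unstable manifold.

Suppose that $p$ is a limit of points of $V^\tau$ as $\tau\to\infty$. Then $f$ is bounded below along the backward trajectory of $p$. That trajectory therefore converges to a critical point, and $p\in\bigcup L_s$.

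By \eqref{eq:nbhd}, for large $\tau$ the Lagrangian $V^\tau$ meets the compact skeleton only in the cores of the $c_s$. After a small perturbation, Lemma \ref{lem:cocore} shows that $V$ is generated by the $L_s$. Now apply Lemma \ref{lem:finite} and Proposition \ref{prop:V}.
\end{proof}

\subsection{Moving the divisor}

The next lemma will take the place of a count of discs through $D_j$.

\begin{lemma}\label{lem:move}
For each $j$, there are Lagrangian spheres $V,V'\subset U$ which are Hamiltonian isotopic in $X\setminus\bigcup_{i\ne j}D_i$, but have different classes in $H_m(U;\Q)$.
\end{lemma}
\begin{proof}
We use classical Picard--Lefschetz theory \cite{Lam81,Pha65}. The vanishing homology of a smooth complete intersection is zero only for linear spaces and odd-dimensional quadrics. As $k\ge2$, the vanishing cycles of both $X$ and $D_j$ are rationally non-zero.

Degenerate $X$ to a complete intersection with one node, lying off the coordinate hyperplanes. Transport the vanishing sphere back through the resulting Liouville deformation. We obtain a Lagrangian sphere $V\subset U$ whose class in $H_m(X;\Q)$ is non-zero.

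Choose a Lefschetz pencil of hyperplane sections containing $D_j$. Up to homotopy, $X\setminus D_j$ is obtained from an affine variety of dimension $m-1$ by attaching $m$-cells, which are dual to the thimbles in $H_m(X,D_j)$. So $V\cdot\Theta\ne0$ for some thimble $\Theta$.

Move $D_j$ once around the corresponding singular member of the pencil. The monodromy changes the class of $V$ in $H_m(X\setminus D_j;\Q)$ by
\[ \pm(V\cdot\Theta)\,\mathrm{tube}(\partial\Theta). \]
This is non-zero, because the kernel of the tube map consists of invariant cycles, and a non-zero vanishing cycle is not invariant.

Perturb the loop of hyperplanes so that the total divisor has normal crossings throughout. The complements then form a loop of Liouville manifolds inside $X\setminus\bigcup_{i\ne j}D_i$, all with the same symplectic form. Transport $V$ around this loop, shrinking by the Liouville flow as necessary, to obtain $V'$. The resulting Lagrangian isotopy is Hamiltonian, since $H^1(S^m)=0$.
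\end{proof}

\subsection{The small eigenvalues}\label{subsec:small}

In this subsection $k\ge1$, and the $a_i$ are arbitrary. Partition $\{1,\ldots,n-1\}$ into sets $I_0,\ldots,I_k$, with $|I_0|=\rho-1$ and $|I_i|=a_i$ for $i\ge1$. For generic forms $g_i$ of degree $a_i$, put
\[ f_{i,\varepsilon}:=z_{I_i}-z_n^{a_i}-\varepsilon g_i,\qquad X_\varepsilon:=\{f_{1,\varepsilon}=\cdots=f_{k,\varepsilon}=0\}. \]
Let $\mathbb L\subset\CP{n-1}$ be the toric fibre on which $|z_j/z_n|^2$ equals $1+\sum a_i$ for $j\in I_0$, and $1$ otherwise. Then $L_0:=\mathbb L\cap X_0$ is a Lagrangian torus in the smooth locus of $X_0$. For small $\varepsilon>0$, let $L_\varepsilon\subset X_\varepsilon\cong X$ be its parallel transport, with the invariant spin structure. Its rank-one local systems are parametrized by $v\in(\C^*)^{n-1}/(\C^*)^k$, where the $i$th factor of $(\C^*)^k$ scales the coordinates in $I_i$.

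\begin{proposition}\label{prop:torus}
For small $\varepsilon$, the torus $L_\varepsilon$ is monotone, with disc potential
\[ \sum_{j\in I_0}v_j+\frac{\prod_{i=1}^k\big(\sum_{j\in I_i}v_j\big)^{a_i}}{v_1\cdots v_{n-1}}+\bw. \]
\end{proposition}
\begin{proof}
\emph{Monotonicity.} For a class in $H_2(X_\varepsilon,L_\varepsilon)$, let $b_j$ be its intersection number with $\{z_j=0\}$. Since $z_{I_i}/z_n^{a_i}$ is close to $1$ on $L_\varepsilon$, we have $\sum_{j\in I_i}b_j=a_ib_n$.

The trace of the parallel transport is isotropic, so areas can be computed on $\mathbb L$. The area is therefore a fixed positive multiple of $b_n+\sum_{j\in I_0}b_j$. The residue volume form with poles along $z_nz_{I_0}=0$ has constant phase on $L_0$. So the Maslov index is $2(b_n+\sum_{j\in I_0}b_j)$.

\emph{Limits.} Consider holomorphic discs of Maslov index $2$ through a fixed point, and let $\varepsilon\to0$. Each non-constant disc component of the limit contributes at least $1$ to $b_n+\sum_{j\in I_0}b_j$. A sphere of degree $d$ contributes $d$ to every $b_j$. So there is no bubbling, unless $\rho=1$ and all $b_j=1$. That class has null-homologous boundary and affects only the constant term. We set it aside.

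The limit is then a disc on $\mathbb L$, so its coordinates are Blaschke products \cite{CO06}. If $b_n=0$, it is the basic disc in the coordinate $z_j$ for some $j\in I_0$. This disc is regular and lies in the smooth locus of $X_0$, so it contributes $v_j$. If $b_n=1$, the equations of $X_0$ force the limit to be the disc $u_0$ whose coordinates are constant multiples of $\zeta^{b_j}$.

\emph{Multiplicities.} Extend the germ of $\mathbb L$ along $L_0$ to a family of totally real germs $\mathbb L_\varepsilon\supset L_\varepsilon$, on which $|1+f_{i,\varepsilon}/z_n^{a_i}|=1$. Along $\mathbb L_\varepsilon$, the section $f_{i,\varepsilon}$ takes values in a real line subbundle of $\cO(a_i)$.

Consider discs $u$ in $\CP{n-1}$, close to $u_0$ and with boundary on $\mathbb L_\varepsilon$. Normalize them so that $u(1)$ is the fixed point and $z_n(u(0))=0$. They form a smooth family of manifolds, because discs on $\mathbb L$ are regular. For $\varepsilon=0$, this manifold is parametrized by the monic numerators $p_j$, of degree $b_j$, of the Blaschke products.

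The section $f_{i,\varepsilon}\circ u$ satisfies a real boundary condition of Maslov index $2a_i$, and vanishes at $1$. So it is zero if and only if its $(a_i-1)$-jet at $0$ is zero. For $\varepsilon=0$, this jet is the class of $\prod_{j\in I_i}p_j$ modulo $\zeta^{a_i}$, multiplied by a unit. Hence the discs in $X_\varepsilon$ are counted by the local degree of
\[ (p_j)\longmapsto\Big(\prod_{j\in I_i}p_j-\zeta^{a_i}\Big)_{1\le i\le k}, \]
which is $\prod_ia_i!/\prod_{j<n}b_j!$.

The orientations used here are the complex ones. Indeed, take a line bundle over the disc with a trivialized real boundary condition. Its sections are canonically oriented by their value at $1$, together with the complex orientation of jets at $0$ \cite[\S8.1]{FOOO09}. Apply this to the summands of the Euler sequence and of the normal bundle.

Summing over the $b_j$ gives the stated formula, with an unknown constant $c$ in place of $\bw$. If $\rho\ge2$, then $c=0$.

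\emph{The constant term.} Suppose that $\rho=1$. Then $c+A$ is a critical value, attained at $v_j=1$. So is $c$, attained where $\sum_{j\in I_1}v_j=0$. A critical point of the potential of a monotone torus gives a non-zero object \cite{CO06,BC12}. So both numbers are eigenvalues of $c_1\star$, and $c=\bw$ by Proposition \ref{prop:qh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $\xi^\rho=A$. Set $v_j=\xi$ for $j\in I_0$, and $v_j=1$ otherwise. This is a critical point of the potential, with value $\bw+\rho\xi$.

For $\xi>0$ it is non-degenerate, because the non-constant monomials have positive coefficients and their exponents span. The other critical points are obtained by scaling the $v_j$, $j\in I_0$, by a $\rho$th root of unity, so they are non-degenerate too.

The corresponding object has Floer cohomology $\Cl_m$ \cite{Cho05,BC12}. It split-generates, because $QH^*(X)_w$ has rank $1$. Clifford algebras are intrinsically formal, and their Morita class depends only on the parity of the rank \cite[\S6.1]{She16}. By Lemma \ref{lem:crit} and \cite{Dyc11}, the mirror category is $D^\pi(\Cl_{n+k-1})$. Finally, $n+k-1\equiv m\pmod2$.
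\end{proof}

\section{Matrix factorization computations}\label{sec:mf}

Let $u_{ij}$ be the canonical section defining the toric divisor of $Y$ indexed by $(i,j)$. Write $u_{i,S}:=\prod_{j\in S}u_{ij}$. Then
\[ x_j=\prod_iu_{ij},\qquad y_i=\prod_ju_{ij}. \]
Each staircase $\sigma$ gives a chart $\C^\sigma$, on which the $u_{ij}$ with $(i,j)\notin\sigma$ are set to $1$. Let $Z:=\{x=y=0\}\subset Y$ be the compact fibre over the origin. For $\lambda\in\C^n$, put
\[ W_0:=-\sum y_i,\qquad W_\lambda:=W_0+\sum\lambda_jr_jx_j^a. \]

The $\bG$-grading corresponds to the action of a torus containing $\Gamma^*$, and $W_\lambda$ has degree $2$. We consider graded factorizations of $W_\lambda$ over $R$, and two specializations:
\begin{enumerate}
\item[(a)] $\bG$-graded factorizations of $W_0$, obtained by setting $r=0$;
\item[(b)] $\Z/2$-graded, $\Gamma^*$-equivariant factorizations, obtained by setting $r_j=1$.
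\end{enumerate}
Morphisms are computed by \v{C}ech complexes for the toric charts. To fix signs, we regard a factorization as a twisted complex over $\cO_Y$ with curvature $W_\lambda$. We write $\{f,g\}$ for the rank-one factorization of $fg$ with $\cO_Y$ in degree $0$, and with $f$ the map into $\cO_Y$. It is contractible wherever $f$ or $g$ is non-zero.

We use two standard facts \cite{Orl11,LinP13,BFK14}. First, the objects supported in a closed subset of the zero fibre are split-generated by coherent sheaves on that subset. Second, restriction to the complement of a closed subset is, up to summands, the quotient by the objects supported there.

\subsection{The mirrors to the chambers}

For any sequence $s$, define a factorization of $W_0$ by
\[ K_s:=\bigotimes_{i=1}^k\{u_{i,[1,s_i]},\,-u_{i,(s_i,n]}\}. \]
Its support meets only the charts with $j_{i-1}\le s_i<j_i$ for all $i$. In particular $K_s\cong0$ unless $s$ is strict. For $k=1$, objects of this type appear in \cite{LP20}.

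\begin{proposition}\label{prop:K}
The cohomology category of the $K_s$, for $s$ strict, is $B\otimes\C$.
\end{proposition}
\begin{proof}
The $i$th factor of $K_s$ is quasi-isomorphic to the structure sheaf of the divisor $\{u_{i,[1,s_i]}=0\}$. Map it to the $i$th factor of $K_t$ by restriction if $s_i\ge t_i$, and by multiplication by $x_{(s_i,t_i]}$ if $s_i<t_i$. Both maps lift to chain maps. Their tensor product $\epsilon_{st}$ is multiplication by $m_{st}$ on the summand $\cO_Y$, and these maps satisfy \eqref{eq:prod}.

In a chart, different rows involve disjoint sets of variables. For one row, the cohomology of the morphism complex is even. It is the quotient of the polynomial ring by
\[ u_{i,[1,\min(s_i,t_i)]}\quad\text{and}\quad u_{i,(\max(s_i,t_i),n]}. \]
It is generated by $1$ if $s_i\ge t_i$, and by $u_{i,(s_i,t_i]}$ otherwise.

Put $Q_i:=J_i(s)\cap J_i(t)$. These quotients are all non-zero exactly when $j_i\in Q_i$ for all $i$. In such a chart, a column $j\in(s_i,t_i]$ meets the staircase only in row $i$, so $x_j=u_{ij}$. Hence the cohomology sheaf of $\mathcal Hom(K_s,K_t)$ is $\cO_{Z_{st}}\cdot\epsilon_{st}$. Here $Z_{st}$ is cut out of the union $O$ of these charts by the sections $u_{i,Q_{i-1}}$ and $u_{i,Q_i}$.

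Suppose that no $Q_i$ is empty, since otherwise both sides vanish. In $O$, the choices of $j_1,\ldots,j_{k-1}$ are independent. So $O$ is the product of an affine space and the varieties $Y_1,\ldots,Y_{k-1}$, where $Y_i$ is the staircase resolution of $\{x_{Q_i}=y'y''\}$. The affine space has coordinates $x_j$ for $j\notin Q_1\cup\cdots\cup Q_{k-1}$.

The equations of $Z_{st}$ are $x_{Q_0}=x_{Q_k}=0$ on the affine space, and $y'=y''=0$ on each $Y_i$. Toric singularities are rational, and $y',y''$ is a regular sequence both on $Y_i$ and on $\{x_{Q_i}=y'y''\}$. Therefore
\[ H^*(Z_{st},\cO)=\C[x_1,\ldots,x_n]/(x_{Q_0},\ldots,x_{Q_k}), \]
concentrated in degree $0$. This agrees with \eqref{eq:B}.
\end{proof}

We now deform the Koszul complexes on the $K_s$. Fix a strict $s$, and choose $p$ with $|J_p(s)|\ge2$. Assign to row $i$ the block $J_{i-1}(s)$ if $i\le p$, and the block $J_i(s)$ if $i>p$. Each block other than $J_p(s)$ is assigned exactly once.

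Replace the $i$th factor of $K_s$ by the factorization with entries $u_{i,J}$ and $-y_i/u_{i,J}$, where $J$ is the assigned block. Choose the order and signs of the entries so that it agrees with the old factor on the charts with $j_i\in J_i(s)$ for all $i$.

The new tensor product is again supported in those charts. Indeed, on its support each row must meet both its block and the complement of its block. Starting from $j_0=1$ and $j_k=n$ and working towards row $p$, this forces $j_i\in J_i(s)$. So the new tensor product is isomorphic to $K_s$.

Whenever the assigned block is a singleton $\{j\}$, replace $-y_i$ by $-y_i+\lambda_jr_jx_j^a$, which is still divisible by $u_{ij}$. Finally, tensor with
\[ \bigotimes_{j\in F(s)}\{x_j,\lambda_jr_jx_j^{a-1}\}. \]
We obtain a factorization $E_s$ of $W_\lambda$, supported in $Z$. At $r=0$ it corresponds to $C_s$ under Proposition \ref{prop:K}.

\subsection{Split-generation}

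\begin{proposition}\label{prop:Egen}
In both specializations \textup{(a)} and \textup{(b)}, the twists of the $E_s$ split-generate the factorizations supported in $Z$.
\end{proposition}
\begin{proof}
For any sequence $s$, put
\[ N_s:=K_s\otimes\bigotimes_{j=1}^n\{x_j,\lambda_jr_jx_j^{a-1}\}. \]
This vanishes unless $s$ is strict. If $f$ divides $x$, a change of basis gives
\[ \{f,g\}\otimes\{x,h\}\cong\{f,g+xh/f\}\otimes\{0,h\}, \]
and similarly if $g$ divides $x$. Tensoring with $\{0,h\}$ is a mapping cone. So $N_s$ is an iterated cone of twists of $E_s$, and it suffices to show that the $N_s$ split-generate.

At a point of $Z$, the pairs $(i,j)$ with $u_{ij}=0$ form a chain which meets every row and every column. Let $s_i$ be the smallest column of this chain in row $i$. This decomposes $Z$ into pieces $Z_s$, indexed by all sequences $s$.

The piece $Z_s$ lies in the chart with $j_{i-1}=s_i$ for all $i$. There it is cut out by the distinct coordinates
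\begin{equation}\label{eq:cell} u_{i,s_i}\ \ (1\le i\le k),\qquad x_j\ \ (j\notin\{s_1,\ldots,s_k\}). \end{equation}
So $Z_s$ is an affine space. The union of the $Z_t$ with $t_i\le s_i$ for all $i$ is closed, and it contains the support of $N_s$.

Refine the product order on sequences to a linear order, and delete from $Y$ all the $Z_t$ preceding $Z_s$. What remains of $N_s$ is supported on $Z_s$. In the chart, it is the tensor product of a Koszul factorization on the coordinates \eqref{eq:cell} with the factors $\{x_j,\lambda_jr_jx_j^{a-1}\}$, $j\in\{s_1,\ldots,s_k\}$. The former is quasi-isomorphic to $\cO_{Z_s}$. The latter have zero differential on $Z_s$, because $a\ge2$.

Thus $N_s$ becomes a non-empty sum of shifted twists of $\cO_{Z_s}$. These split-generate the objects supported on the affine space $Z_s$. The result follows by induction along the linear order.
\end{proof}

\subsection{Computation of Hochschild cohomology}

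Let $\mathscr B_\lambda$ be the graded $R$-linear category with objects $E_s$. Let $\mathscr H$ be a minimal model of its reduction modulo $\fm$. Write $\Delta_\lambda$ for the structure sheaf of the diagonal, regarded as a factorization of $W_\lambda\boxminus W_\lambda$ on $Y\times Y$ over $R$. Write $\Delta$ for its reduction modulo $\fm$.

\begin{lemma}\label{lem:HH}
The natural maps
\[ \mathrm{Ext}^*(\Delta,\Delta)\to HH^*(\mathscr H),\qquad \mathrm{Ext}^*(\Delta_\lambda,\Delta_\lambda)\to HH^*(\mathscr B_\lambda|R) \]
are isomorphisms. In particular $HH^*(\mathscr H)$ is a graded subquotient of $\bigoplus H^q(Y,\Lambda^pT_Y)$. Here a class of torus weight $\nu$ has degree $p+q+\deg\nu$.
\end{lemma}
\begin{proof}
There is a finite spectral sequence from $\mathrm{Ext}^*_{Y\times Y}(\cO_Y,\cO_Y)=\bigoplus H^q(Y,\Lambda^pT_Y)$ to $\mathrm{Ext}^*(\Delta,\Delta)$. The former is finitely generated over $\cO(Y)$. So the heights occurring in the latter are bounded below.

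Apply the proof of Proposition \ref{prop:Egen} to the cells $Z_s\times Z_t$. It shows that the objects $E_s\boxtimes E_t^\vee$ split-generate the factorizations supported in $Z\times Z$. Hence graded $\mathscr H$-bimodules are equivalent to quasi-coherent factorizations with that support (compare \cite{Pre11}). The diagonal bimodule corresponds to the local cohomology $\Delta^Z$ of $\Delta$ along $Z\times Z$.

Therefore $HH^*(\mathscr H)=\mathrm{Ext}^*(\Delta^Z,\Delta)$. This is computed by the homotopy limit, over $l$, of $\mathrm{RHom}(\Delta,\Delta)$ tensored with the Koszul complex on all the $x_j^l$ and $y_i^l$. These variables have positive height. So in each degree the system stabilizes to $\mathrm{Ext}^*(\Delta,\Delta)$.

The second isomorphism follows from the first by the $\fm$-adic filtration, since the $r_j$ also have positive height.
\end{proof}

Each character of the torus of $Y$ can be written uniquely as $x^{\bm v}y^{\bm e}$, with $\bm v\in\Z^n$, $\min v_j=0$ and $\bm e\in\Z^k$. Its order along the divisor $(i,j)$ is $v_j+e_i$.

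\begin{lemma}\label{lem:poly}
Suppose that the character $x^{\bm v}y^{\bm e}$ occurs in $H^q(Y,\Lambda^pT_Y)$. Then all $e_i\ge-1$. Put $I:=\{i:e_i=-1\}$ and $J:=\{j:v_j=0\}$. If $I\ne\emptyset$, then $p+q\ge|I|+|J|-1$.
\end{lemma}
\begin{proof}
Let $\mu$ be the given character multiplied by $y_1\cdots y_k$. Its value on the ray $(i,j)$ is $v_j+e_i+1$.

Let $\xi$ be a generic point in the support of the fan. For each staircase $\sigma$, write $\xi=\sum_{\alpha\in\sigma}\xi_\alpha\alpha$, and put $\sigma^-:=\{\alpha:\xi_\alpha<0\}$. The Bia{\l}ynicki-Birula cells of $\xi$ are the subspaces $\{u_\alpha=0:\alpha\in\sigma^-\}\subset\C^\sigma$. They filter $Y$, so our character must occur in the local cohomology along one of them.

That local cohomology lies in degree $q=|\sigma^-|$. It has a basis of elements $u^{\bm b}\partial_S$, where $S\subset\sigma$, $|S|=p$, and $b_\alpha<0$ exactly for $\alpha\in\sigma^-$. Consequently:
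\begin{itemize}
\item $\mu(\alpha)\le0$ for $\alpha\in\sigma^-$;
\item $\mu(\alpha)\ge0$ for $\alpha\in\sigma\setminus\sigma^-$, with equality only if $\alpha\in S$.
\end{itemize}
Every term of $\mu(\xi)=\sum\xi_\alpha\mu(\alpha)$ is therefore non-negative. As $\xi$ was arbitrary, $\mu$ is non-negative on the support of the fan. This says that $e_i\ge-1$.

The face $\tau$ on which $\mu$ vanishes is spanned by $I\times J$, and has dimension $|I|+|J|-1$. Each ray of $\sigma$ lying in $\tau$ belongs to $\sigma^-\cup S$. So $p+q$ is at least the number of such rays.

Let $\xi$ tend to a generic point $\xi_0$ of $\tau$. After passing to a subsequence, we may assume that $\sigma$ is fixed. For $\alpha\notin\tau$ we have $0\le\xi_\alpha\le\mu(\xi)\to0$. So $\xi_0$ lies in the span of the rays of $\sigma$ in $\tau$, and there must be $\dim\tau$ of them.
\end{proof}

\begin{proposition}\label{prop:D2}
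The category $\mathscr H$ satisfies \textup{(D2)}. Moreover, the degree $2$ part of $HH^*(\mathscr H)\cdot r_j$ is spanned by $r_jx_j^a$.
\end{proposition}
\begin{proof}
Let $\bm c\ne0$, and write $r^{\bm c}=r^{\bm c'}T^d$ with $\min c'_j=0$. Take a class in $H^q(Y,\Lambda^pT_Y)$ with character $x^{\bm v}y^{\bm e}$. Its product with $r^{\bm c}$ has degree $2$ exactly when $\bm v=a\bm c'$ and
\begin{equation}\label{eq:deg} p+q+2\sum e_i+2|\bm c'|+2d\rho=2. \end{equation}

Suppose that $I\ne\emptyset$ in Lemma \ref{lem:poly}. Since $|I|\le k$ and $|J|\ge n-|\bm c'|$, the left side of \eqref{eq:deg} is at least
\[ |J|-|I|-1+2|\bm c'|+2d\rho\ \ge\ m+|\bm c'|+2d\rho\ \ge\ 3. \]
This is a contradiction, so all $e_i\ge0$.

Now \eqref{eq:deg} forces $p=q=0$, $\bm e=0$ and $|\bm c'|+d\rho=1$. The only possibilities are $r_jx_j^a$ and, if $\rho=1$, $T$. Lemma \ref{lem:HH} completes the proof.
\end{proof}

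\subsection{The big eigenvalue}

\begin{proof}[Proof of Theorem \ref{thm:big}]
Let $\mathscr A$ be the subcategory of the relative Fukaya category with objects $V_s$. By Propositions \ref{prop:V} and \ref{prop:K}, both $\mathscr A$ and $\mathscr B_\lambda$ reduce modulo $\fm$ to the category of the complexes $C_s$. We regard both as deformations of $\mathscr H$. Conditions (D1) and (D2) hold by \S\ref{subsec:fermat} and Proposition \ref{prop:D2}.

Differentiating the equation $\delta^2=W_\lambda$ satisfied by the differentials of the $E_s$ gives
\begin{equation}\label{eq:KS} [\partial\mu^*/\partial r_j]=\lambda_jx_j^a\quad\text{in }HH^*(\mathscr B_\lambda|R). \end{equation}
By Proposition \ref{prop:D2}, we can therefore choose $\lambda$ so that $\mathscr A$ and $\mathscr B_\lambda$ have the same first-order classes.

\emph{Step 1: no $\lambda_j$ is zero.} Suppose that $\lambda_j=0$. Add to $\mathscr A$ the spheres $V$ and $V'$ of Lemma \ref{lem:move}. By Proposition \ref{prop:allcompact}, this does not change the Hochschild cohomology at $r=0$. So (D2) still holds, and the $j$th first-order class is still zero. By Proposition \ref{prop:vers}, the enlarged deformation is trivial over $R/(r_i:i\ne j)$.

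Setting $r_j=1$ gives the $\Z/2$-graded exact Fukaya category of $X\setminus\bigcup_{i\ne j}D_i$, in which $V$ and $V'$ are isomorphic. They are therefore isomorphic in the $\Z/2$-graded exact Fukaya category of $U$. Taking Euler characteristics of Floer cohomology, they have the same intersection number with every cocore. Hence they are rationally homologous in $U$, contradicting Lemma \ref{lem:move}.

\emph{Step 2: the equivalence.} By Proposition \ref{prop:vers}, $\mathscr A$ is isomorphic to $\mathscr B_\lambda$ with curvature $wT$, for some $w$. Comparing curvatures shows that $w(V_s)=w$ for all $s$. The isomorphism is strictly unital, so we may remove the curvature from both sides.

Now set $r_j=1$. As in Lemma \ref{lem:crit}, the critical points of $W_\lambda$ outside $Z$ are given by
\begin{equation}\label{eq:beta} \lambda_jx_j^a=\beta,\qquad y_i=a\beta,\qquad \beta^\rho=A\lambda_1\cdots\lambda_n. \end{equation}
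At these points $W_\lambda=\rho\beta\ne0$. So every factorization of $W_\lambda$ is supported in $Z$.

By (R2) and Proposition \ref{prop:Egen}, the lifts of the $V_s$ split-generate a subcategory of $D^\pi\cF(X)_w$ which is equivalent to $D^\pi MF^{\Gamma^*}(Y,W_\lambda)$. This category is homologically smooth \cite{LinP13,Pre11}, a property which is preserved by passing to equivariant objects for a finite group in characteristic zero.

It also contains two non-zero objects with no morphisms between them. To see this, take the origins of two charts in which every row has length at least $2$. There are $\binom{n-2}{k-1}\ge2$ such charts, and their origins are singular points of $W_\lambda^{-1}(0)$. Their skyscraper sheaves are the required objects.

Lemma \ref{lem:auto} now gives
\[ D^\pi\cF(X)_w\cong D^\pi MF^{\Gamma^*}(Y,W_\lambda). \]
In particular $w$ is an eigenvalue of $c_1\star$. It is not a small one, by Theorem \ref{thm:small}, because any two non-zero objects of $D^\pi(\Cl_m)$ have a non-zero morphism between them. So $w=\bw$.

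\emph{Step 3: $\lambda_1\cdots\lambda_n=1$.} By (R3) and \eqref{eq:KS}, the closed--open map sends $P-\bw T$ to the function $\tilde\beta:=\lambda_1r_1x_1^a$. Apply it to the homogeneous form of \eqref{eq:giv}. This shows that
\[ \tilde\beta^{m+1}-AT\tilde\beta^{m+1-\rho} \]
vanishes in $HH^*(\mathscr B_\lambda|R)$. By Lemma \ref{lem:HH}, it acts as zero on $\Delta_\lambda$.

Set $r_j=1$. If $p$ is a critical point of $W_\lambda$, then the fibre of $\Delta_\lambda$ at $(p,p)$ is non-zero. So our function vanishes at $p$. At the points \eqref{eq:beta}, this says that $\beta^\rho=A$. Hence $\lambda_1\cdots\lambda_n=1$.

We can therefore choose $a$th roots of the $\lambda_j$ whose product is $1$. Scaling the $x_j$ by these roots is a $\Gamma^*$-equivariant automorphism of $Y$, and it identifies $W_\lambda$ with $W-\bw$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFK14} M. Ballard, D. Favero, L. Katzarkov, \emph{A category of kernels for equivariant factorizations and its implications for Hodge theory}, Publ. Math. IH\'ES 120 (2014).
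\bibitem{BC12} P. Biran, O. Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).
\bibitem{CDGG24} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini, R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
\bibitem{Cho05} C.-H. Cho, \emph{Products of Floer cohomology of torus fibers in toric Fano manifolds}, Comm. Math. Phys. 260 (2005).
\bibitem{CO06} C.-H. Cho, Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem{CE12} K. Cieliebak, Y. Eliashberg, \emph{From Stein to Weinstein and back}, AMS, 2012.
\bibitem{DTVW26} L. Diogo, D. Tonkonog, R. Vianna, W. Wu, \emph{An open-string quantum Lefschetz formula: monotone case}, arXiv:2612.15246.
\bibitem{Dyc11} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).
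\bibitem{Efi12} A. Efimov, \emph{Homological mirror symmetry for curves of higher genus}, Adv. Math. 230 (2012).
\bibitem{ElA21} M. El Alami, \emph{SYZ for index 1 Fano hypersurfaces in projective space}, arXiv:2110.10728.
\bibitem{ElA23} M. El Alami, \emph{An open GW-formula for Lagrangians in Fano varieties}, arXiv:2305.02102.
\bibitem{FOOO09} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem{GI19} S. Galkin, H. Iritani, \emph{Gamma conjecture via mirror symmetry}, arXiv:1508.00719.
\bibitem{Gan16} S. Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.
\bibitem{GHHPS24} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano, N. Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.
\bibitem{GPS20} S. Ganatra, J. Pardon, V. Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).
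\bibitem{GPS24} S. Ganatra, J. Pardon, V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem{Giv96} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).
\bibitem{HV00} K. Hori, C. Vafa, \emph{Mirror symmetry}, arXiv:hep-th/0002222.
\bibitem{Ke18} H.-Z. Ke, \emph{On Conjecture $\mathcal O$ for projective complete intersections}, arXiv:1809.10869.
\bibitem{Lam81} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981).
\bibitem{Laz19} O. Lazarev, \emph{Geometric and algebraic presentations of Weinstein domains}, arXiv:1910.01101.
\bibitem{LLLM24} S. Lee, Y. Li, S.-Y. Liu, C. Y. Mak, \emph{Fukaya categories of hyperplane arrangements}, arXiv:2405.05856.
\bibitem{LP20} Y. Lekili, A. Polishchuk, \emph{Homological mirror symmetry for higher-dimensional pairs of pants}, Compos. Math. 156 (2020).
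\bibitem{LP21} Y. Lekili, A. Polishchuk, \emph{Homological mirror symmetry for the symmetric squares of punctured spheres}, arXiv:2105.03936.
\bibitem{LinP13} K. Lin, D. Pomerleano, \emph{Global matrix factorizations}, Math. Res. Lett. 20 (2013).
\bibitem{MSZ23} H. Morimura, N. Sibilla, P. Zhou, \emph{Homological mirror symmetry for complete intersections in algebraic tori}, arXiv:2303.06955.
\bibitem{NNU10} T. Nishinou, Y. Nohara, K. Ueda, \emph{Toric degenerations of Gelfand--Cetlin systems and potential functions}, Adv. Math. 224 (2010).
\bibitem{Orl11} D. Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. 226 (2011).
\bibitem{Pha65} F. Pham, \emph{Formules de Picard--Lefschetz g\'en\'eralis\'ees et ramification des int\'egrales}, Bull. Soc. Math. France 93 (1965).
\bibitem{Pre11} A. Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.
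\bibitem{San21} F. Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, Int. Math. Res. Not. (2021).
\bibitem{Sei02} P. Seidel, \emph{Fukaya categories and deformations}, Proc. ICM Beijing, 2002.
\bibitem{Sei11} P. Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. 20 (2011).
\bibitem{She11} N. Sheridan, \emph{On the homological mirror symmetry conjecture for pairs of pants}, J. Differential Geom. 89 (2011).
\bibitem{She16} N. Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016); arXiv:1306.4143.
\bibitem{Smi12} I. Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. 189 (2012).
\end{thebibliography}

\end{document}
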